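\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Uniformization by a bounded domain]{Uniformization by a bounded domain is not an algebraic property, and does not imply asphericity}
\author{Claude}
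\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a projective surface whose universal cover is a bounded domain in $\CC^2$, while the universal cover of one of its Galois conjugates is not even homeomorphic to an open subset of $\CC^2$. Thus Kazhdan's conjugation theorem, and the characterizations by holomorphic tensors known for symmetric domains, have no analogue for the class of all bounded domains. In each dimension $n\geq 3$ we also construct simply connected bounded domains which have compact quotients and are not contractible. Both results follow from an embedding theorem for coverings of the ball branched along sparse arrangements of intersecting hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Which compact complex manifolds $X$ have a universal covering $\tilde X$ biholomorphic to a bounded domain $\Omega\subset\CC^n$? This basic question of uniformization theory is the starting point of the paper \cite{CaDS2} of Catanese and Di Scala.

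\noindent
Two necessary conditions are classical: $X$ is projective with $K_X$ ample \cite{Kodaira}, and $\Omega$ is holomorphically convex \cite{Siegel}.

\noindent
The classical examples are the bounded symmetric domains \cite{Borel} and the universal coverings of iterated Kodaira fibrations \cite{Bers,Griffiths}. All of these are contractible. A domain with a compact quotient is also contractible if its boundary is of class $C^1$ \cite[Proposition 3.3]{Zimmer}. If it is semialgebraic it is even symmetric, according to the preprint \cite{OAI}, which answers a question of \cite{KP}.

\noindent
Uniformization by a symmetric domain can be recognized algebraically. The criterion is an equality of Chern numbers for the ball \cite{Yau}, and the existence of a suitable holomorphic tensor for polydisks, tube domains and domains without ball factors \cite{CaFr,CaDS1,CaDS2}; see \cite{CaFr2} for orbifolds. Such criteria are insensitive to automorphisms of $\CC$, and they reprove and sharpen the following result.

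\begin{theo}[Kazhdan \cite{Kazhdan}]
If the universal covering of a projective manifold $X$ is a bounded symmetric domain, then so is that of $X^\tau$, for every $\tau\in\mathrm{Aut}(\CC)$.
\end{theo}

Iterated Kodaira fibrations are stable under conjugation as well, although their universal coverings have moduli \cite{GR}. One could therefore hope for an algebraic answer to the opening question. Our main result shows that there is none.

\begin{theo}\label{galois}
Let $n\geq 2$, and let $\tau\in\mathrm{Aut}(\CC)$ satisfy $\tau(\sqrt5)=-\sqrt5$. There is a projective manifold $X$ of dimension $n$ such that

1) $\tilde X$ is biholomorphic to a contractible bounded domain in $\CC^n$;

2) the universal covering of $X^\tau$ is not biholomorphic to a bounded domain.

For $n=2$, the universal covering of $X^\tau$ is not homeomorphic to any open subset of $\CC^2$.
\end{theo}

\begin{corollary}
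In dimension $n\geq2$, no condition invariant under $\mathrm{Aut}(\CC)$ characterizes the projective manifolds uniformized by a bounded domain. In particular this cannot be done by Chern numbers, by the \'etale homotopy type, or by the existence of holomorphic tensors satisfying algebraic conditions defined over $\QQ$.
\end{corollary}

Conjugation has long been known to change fundamental groups \cite{Serre,BCG}. Here it destroys the uniformization itself.

Our second result shows that the classical examples are also misleading about topology. We know of no earlier example of this kind.

\begin{theo}\label{spheres}
For $2\leq k\leq n-1$ there is a projective manifold of dimension $n$ whose universal covering is biholomorphic to a bounded domain in $\CC^n$ and homotopy equivalent to a non-empty wedge of $k$-spheres.
\end{theo}

We do not know whether a simply connected bounded domain in $\CC^2$ with a compact quotient must be contractible.

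\smallskip
Both theorems rest on the following one, whose terms are explained in Definition \ref{cluster}.

\begin{theo}\label{embed}
For every finite list $\sL$ of clusters there is $R$ with the following property. If $\sA$ is an $R$-sparse arrangement of type $\sL$ in the ball $\BB\subset\PP^n$, then the universal branched covering $M(\sA)$ is biholomorphic to a bounded domain in $\CC^n$. It is homotopy equivalent to a wedge of models $T_J$, $J\in\sL$.
\end{theo}

The proofs go as follows.
\begin{enumerate}
\item The covering of the ball branched along at most $n$ hyperplanes can be turned inside out at a boundary point, so that it fits in a small boundary cap (section 2).
\item Nearly trivial gluing maps can be split, with constants independent of the number of caps (section 3).
\item We build $M(\sA)$ by inserting models in caps, and embed a thickening of each stage in a thickening of the previous one. A normal family argument gives Theorem \ref{embed} (section 4).
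\item Hyperplanes which bound a real simplex produce a sphere in the branched covering. This gives Theorem \ref{spheres} (section 5).
\item For three lines in the $2$-ball the sphere has non-zero self-intersection, so the covering is not a domain. After conjugation the triangle would have to be spherical; hence it cannot close up, and Theorem \ref{embed} applies (section 6).
\end{enumerate}

Our manifolds are branched coverings of the kind studied in \cite{Hirzebruch,MS,Zheng}, and their existence comes from a theorem of Stover and Toledo \cite{ST}. Step (1) is related to the exposing of boundary points \cite{DFW}, step (2) is a uniform version of Forstneri\v c's splitting lemma \cite[Theorem 4.1]{Forstneric}, and step (3) resembles the connected sum of spherical hypersurfaces \cite{BS}. The use of a Hecke correspondence in section 6 follows Kazhdan.

\section{Clusters of hyperplanes and their models}

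Let $n\geq2$, and let $\BB\subset\PP^n$ be the set of negative lines for a Hermitian form $\langle\ ,\ \rangle$ of signature $(n,1)$. A {\bf hyperplane} means a projective hyperplane $H$ which meets $\BB$. It has an equation $x_H=\langle\cdot,e_H\rangle=0$ with $\langle e_H,e_H\rangle=1$.

\begin{defin}\label{cluster}
1) A {\bf cluster} is a set of at most $n$ hyperplanes, any two of which meet in $\BB$, such that all principal minors of the Gram matrix of the $e_H$ are non-zero.

2) Let $\sL$ be a finite list of clusters, closed under taking subsets. A set $\sA$ of hyperplanes is an {\bf $R$-sparse arrangement of type $\sL$} if the members of $\sA$ meeting any given hyperbolic ball of radius $R$ form a cluster congruent under $PU(n,1)$ to a member of $\sL$.

3) $M(\sA)$ is the universal covering of the orbifold $\BB$ with multiplicity $2$ along each member of $\sA$. It is a manifold, since $\sA$ has normal crossings and each member has a global equation on $\BB$.

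4) Let $J$ be a set of linearly independent hyperplanes, and $y_0$ a linear form without zeros on $\overline\BB$. Let $\widehat T_J$ be the covering of $\{y_0\neq0\}$ obtained by adjoining the square roots of $x_H/y_0$, $H\in J$. The {\bf model} $T_J$ is the part of $\widehat T_J$ over $\BB$. Near $\overline T_J$ the manifold $\widehat T_J$ does not depend on $y_0$.
\end{defin}

{\bf Siegel coordinates} are affine coordinates $(z,w)\in\CC^{n-1}\times\CC$, defined off the tangent hyperplane at a point $\infty\in\partial\BB$, in which
$$\BB=\{q<0\},\qquad q=|z|^2-\re w .$$
The invariant metric is $\omega_\BB=-\ddb\log(-q)$. Heisenberg translations preserve $q$, and the dilation $(\lambda^{1/2}z,\lambda w)$ multiplies it by $\lambda$. We put $u_*=q/|w+1|^2$. This is a smooth defining function near $\overline\BB$.

A hyperplane through $\infty$ is called {\bf vertical}. Its equation is $\ell(z)=0$, with $\ell$ affine and with linear part of norm one. Any other hyperplane has an equation $w=2z\cdot\bar z_0+w_0$. On it $-q=h-|z-z_0|^2$, and we call $h>0$ its {\bf height}. Suppose that it has height at most $h$ and contains a point of $\BB$ with $|z|^2,|w|=O(h)$. Then $|z_0|^2,|w_0|=O(h)$, and all its points in $\overline\BB$ satisfy the same bounds.

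If $I$ is a cluster of vertical hyperplanes, its Gram matrix is that of the linear parts of the $\ell_i$. These are therefore uniformly independent for clusters of type $\sL$, and we complete them by orthonormal linear forms $t$, orthogonal to them. The covering
$$S_I=\{(v,z,w)\mid v_i^2=\ell_i(z),\ i\in I\}$$
is $\CC^n$, with coordinates $(v,t,w)$. If the $\ell_i$ are linear, dilations lift to $(\lambda^{1/4}v,\lambda^{1/2}t,\lambda w)$.

Now let $J$ be a cluster whose vertical members $I\neq J$ contain $\{z=0\}$. Fix a point $\xi\in\overline T_J$ over $\infty$. Near $\xi$ the covering is branched only along $I$. So for large $K_1$ the {\bf neck}
$$\sN=\{|w|>K_1,\ q<|w|/4\}\subset S_I$$
is identified with an open subset of $\widehat T_J$ close to $\xi$. For small $\eta>0$, the {\bf body} $\sB$ is the subset $\{u_*<\eta\}$ of $\widehat T_J$, with the component of $\{|w|\geq2K_1\}$ through $\xi$ removed.

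\begin{lemma}\label{expose}
For $K_1$ large and then $\eta$ small, there is an injective holomorphic map $E\colon\sN\cup\sB\to S_I$ which is bounded on $\sB$ and satisfies on $\sN$
$$E(v,t,w)=\big(v+O(1),\ t+O(|w|^{1/4}),\ w+O(|w|^{3/4})\big).$$
The constants can be kept fixed when $J$ varies slightly, its vertical members continuing to contain $\{z=0\}$.
\end{lemma}

\begin{proof}
Write the non-vertical members as $y_j=0$, $j\geq1$, where $y_j-w$ is affine in $z$. For $c$ large, $y_0=y_1+c$ has no zero on $\overline\BB$, and there
\begin{equation}\label{peak}
1-|y_1/y_0|^2=c\,(2\re y_1+c)/|y_0|^2\geq(1+|z|^2)/|y_0|^2 .
\end{equation}
Complete the $y_j,\ell_i$ to a basis of the affine functions by functions $m_l$ of $z$ alone. There is at least one $m_l$, since $|J|\leq n$. The functions $a_j=\sqrt{y_j/y_0}$, $b_i=\sqrt{\ell_i/y_0}$, $p_l=m_l/y_0$ embed $\widehat T_J$ in $\CC^{n+1}$ as a hypersurface
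$$\sum\alpha_ja_j^2+\sum\beta_ib_i^2+\sum\gamma_lp_l=1,$$
and we choose the signs so that $\xi=(1,\dots,1;0;0)$.

By \eqref{peak}, on $\overline T_J$ the function $\re(1-a_1)\geq\frac14(1-|a_1|^4)$ dominates the fourth power of the distance to the finite set over $\infty$. Put $f=1-a_1+\eta_1\sum_{j\geq2}(1-a_j)^6$. The added term is positive at the points over $\infty$, other than $\xi$, where $a_1=1$. So for small $\eta_1>0$ and some $c'>0$,
\begin{equation}\label{f}
\re f(x)\geq c'|x-\xi|^4\ \text{ on }\overline T_J,\qquad f=1-a_1+O(|x-\xi|^5).
\end{equation}
We use $f$ in place of $a_1$ as a coordinate on $\CC^{n+1}$.

We claim that there is a polynomial map $\Phi\colon\CC^{n+1}\to\CC^n$ which embeds a neighbourhood of $\overline T_J$ in $\widehat T_J$, and one of whose components satisfies \eqref{f}. If some $\gamma_l\neq0$, just omit the coordinate $p_l$.

Otherwise $\widehat T_J=Q\times\CC^{n+1-|J|}$, where $Q\subset\CC^{|J|}$ is a smooth affine quadric. The Euler field $\nu_0$ is transverse to $Q$. Since $1-a_1^2=c/y_0$, the differential of $f|_Q$ at $\xi$ is non-zero. Hence there is a linear vector field $\nu_1$ tangent to $Q$ with $(\nu_1f)(\xi)\neq0$. Choose a polynomial $P$ such that $\nu=\nu_0+P\nu_1$ satisfies $\nu f=O(|x-\xi|^5)$. In the coordinates $x=(f,a_2,\dots,b)$ set
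$$\Phi(x,p_1,p')=(x+\eta_2\,p_1\nu(x),\ p').$$
For small $\eta_2>0$ this is an embedding near $\overline T_J$, by the tubular neighbourhood theorem, and its first component still satisfies \eqref{f}. This proves the claim.

Near $\xi$ we have local coordinates $(v',t',w')=(v/\sqrt w,\,t/w,\,1/w)$, to which we give the weights $1,2,4$. The distinguished component of $\Phi$, multiplied by $2/c$, equals $w'$ up to terms of higher weight; call it $\Phi_w$. The other components are local coordinates on $\{w'=0\}$. After an affine change of these, and a shear subtracting from the $t$-components a quadratic form in the $v$-components, we have
$$\Phi=(\Phi_v,\Phi_t,\Phi_w)=(v',t',w')+\text{terms of higher weight}.$$
On $\sN$ a monomial of weight $d$ is $O(|w|^{-d/4})$. So $\Phi_w=w^{-1}(1+O(|w|^{-1/4}))$ avoids $(-\infty,0]$ there, once $K_1$ is large. By \eqref{f}, $\re\Phi_w$ has a positive lower bound on $\sB$ once $\eta$ is small. Hence
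$$E=\big(\Phi_v/\sqrt{\Phi_w},\ \Phi_t/\Phi_w,\ 1/\Phi_w\big)$$
is well defined and injective, and has the stated bounds.

When $J$ varies we keep the polynomial map of the claim. The hypersurface moves continuously and still passes through $\xi$, the second formula in \eqref{f} persists, and the affine change and the shear vary continuously. Being an embedding near $\overline T_J$, and positivity of $\re\Phi_w$ on $\overline\sB$, are open conditions.
\end{proof}

\section{Stages and the splitting lemma}

Fix $\sL$ and an $R$-sparse arrangement $\sA$ of type $\sL$. Fix also a smooth function $\chi$ and a number $C_0$ with
$$0\leq\chi''\leq\tfrac18,\qquad\chi(s)=0\ \ (s\leq3),\qquad\chi(s)=s-C_0\ \ (s\geq2C_0).$$
We shall choose constants in the order
$$C_1,\ \delta,\ K_0,\ \kappa,\ L,\ \epsilon,\ \theta_{n-1}\geq\dots\geq\theta_0,\ R .$$
Latin letters are large, Greek letters are small, and each depends only on $\sL$ and its predecessors. We put $\theta_i=\theta_{n-1}$ for $i\geq n$. The letters $C,c$ denote positive constants depending only on $\sL,C_1,\delta,K_0,\kappa$.

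\begin{defin}
A {\bf stage} is a complex $n$-manifold $W$ with a holomorphic map $\pi\colon W\to\PP^n$ and a smooth function $u\colon W\to(-\infty,4\delta)$. We require that $\{u\leq s\}$ be compact for $s<4\delta$, that $M=\{u<0\}$ be connected and equal to $\pi^{-1}(\BB)$, and that the following hold.
\begin{itemize}
\item[(S1)] Near each point of $M$, the map $\pi$ extracts the square roots of the equations of some (possibly none) of the members of $\sA$ through the image point. We say that $\pi$ is ramified along these.
\item[(S2)] On $M$, the function $\psi=-\log(-u)$ is locally the pull back of a smooth function on $\BB$ with $\ddb\psi\geq\frac12\omega_\BB$, whose covariant derivatives of orders $1$ to $4$ are bounded by $C_1$.
\item[(S3)] Each $p$ with $u(p)\geq-1$ is the centre of a {\bf flat chart}. This consists of Siegel coordinates with $z(p)=0$ and $w(p)$ real, a set $I\subset\sA$ of vertical hyperplanes meeting the box $P=\{|z|,|w|<K_0\}$, a function $\phi$ with $\|\phi\|_{C^4(P)}\leq\kappa$, and an isomorphism over $\PP^n$ of a neighbourhood of $p$ with $\{e^\phi q<4\delta\}\subset S_I|_P$, under which $u=e^\phi q$.
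\item[(S4)] Call a component $F$ of $\pi^{-1}(H)\cap M$, $H\in\sA$, {\bf free} if $\pi$ is not ramified along $H$ at its points. Let $i(F)$ be the number of hyperplanes along which $\pi$ is ramified at some point of $F$. Then $\max_F(-u)\leq\theta_{i(F)}$ for every free $F$.
\end{itemize}
The {\bf cap} of a flat chart is its subset $\{|w|\leq3/4\}$. On it $u>-1$.
\end{defin}

\begin{rem}\label{zoom}
Flat charts are produced by zooming. Suppose that, over a ball of definite size about $\pi(p)$ in a bounded region of some Siegel coordinates, the covering is an $S_I$ and $u=\Lambda e^\phi q$ with $\phi$ bounded in $C^4$. If $\Lambda$ is large in terms of these bounds and $-1\leq u(p)<4\delta$, then $p$ is the centre of a flat chart. Indeed, translate $p$ to the axis, dilate by $\Lambda e^{\phi(0)}$, and discard the hyperplanes which miss the new box. The new $\phi$ is $O(\Lambda^{-1/2})$.

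In particular, for a cluster $J$ and large $\Lambda$, the function $\Lambda u_*$ has flat charts on $\widehat T_J$. They are as small as we please, locally uniformly in $J$. To see this, note that the members of $J$ through a point of $\partial\BB$ intersect in a non-degenerate subspace. This contains another point of $\partial\BB$, which we may take as $\infty$. Compactness does the rest.
\end{rem}

Put $\rho_0=-\log(5\delta-u)$. Where $u\leq-1/2$, (S2) gives $\ddb\rho_0\geq\frac15\omega_\BB$ if $\delta$ is small. In a flat chart, $\ddb\rho_0$ is within a factor $2$ of the pull back of $-\ddb\log(5\delta-q)$ if $\kappa$ is small. The latter is a complete metric on $\{q<5\delta\}$. We may therefore choose $K_0$, depending on $\delta$, so that:
\begin{equation}\label{caps}
\parbox{0.8\textwidth}{if two caps meet, each lies in the part $\{|z|,|w|\leq K_0/2\}$ of the chart of the other.}
\end{equation}

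\begin{lemma}\label{bounded}
On every stage there is a function $\rho=\rho_0+O(1)$ with the following property. Each point of $\{u\leq3\delta\}$ has a holomorphic chart onto the unit ball in which $\omega=\ddb\rho$ is uniformly comparable to the Euclidean metric, and the derivatives of $\rho$ of orders $1$ to $4$ are bounded. The constants do not depend on the stage.
\end{lemma}

\begin{proof}
By (S3) and Lemma \ref{transverse}, each point has a neighbourhood of uniform size on which $\pi$ extracts square roots $v_i$ of uniformly independent affine functions. Downstairs, in the same affine coordinates, $\rho_0$ is uniformly strictly plurisubharmonic with bounded derivatives. It remains to correct the degeneracy of its Levi form along $v_i=0$.

Near the ramification divisor over $H$ consider the intrinsic function
$$\sigma_H=\left(\frac{|x_H(Z)|^2}{\langle Z,Z\rangle}\cdot\frac{u}{5\delta-u}\right)^{1/2},$$
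where $Z$ is a vector representing the image point. Locally $\sigma_H=|v|^2e^\beta$, where $\beta$ comes from downstairs and has bounded derivatives. Fix a small $\sigma_0$ and a smooth function $\lambda$ with $\lambda(s)=s-\sigma_0$ for $s\leq\sigma_0/2$ and $\lambda(s)=0$ for $s\geq2\sigma_0$. Extend $\lambda(\sigma_H)$ by zero outside the tube about this divisor. Its Levi form is at least $-C\ddb\rho_0$ everywhere, and at least $c\,i\,dv\wedge d\bar v-C\ddb\rho_0$ where $\sigma_H\leq\sigma_0/2$. At most $n$ tubes contain any point. So $\rho=\rho_0+c_1\sum_H\lambda(\sigma_H)$ works for a small $c_1>0$.
\end{proof}

Distances on $W$ now refer to $\omega$. Consider finitely many flat charts with disjoint caps; we allow the charts to be moved by a small Heisenberg translation. For $1\leq s\leq3$ put
\begin{align*}
A_s&=\{u<s\delta\}\setminus\textstyle\bigcup\{|w|\leq(5-s)/16\},\\
B_s&=\textstyle\bigcup\{u<s\delta,\ |w|<(5+s)/16\},
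\end{align*}
the unions being taken over these caps.

\begin{lemma}\label{split}
If $\epsilon$ is small, the following holds for every stage and any number of caps. Let $\gamma$ be a holomorphic map on $A_3\cap B_3$ with $|\gamma-\id|\leq\epsilon$ in the coordinates $(v,t,w)$. Then there are injective holomorphic maps $\alpha\colon A_2\to W$ and $\beta\colon B_2\to W$ such that $\alpha=\beta\circ\gamma$ on $A_1\cap B_1$. They move each point $p$ by at most $C\epsilon/(1+|u(p)|)$.
\end{lemma}

\begin{proof}
We first solve the linear problem. Let $\zeta$ be a bounded holomorphic vector field on $A_s\cap B_s$, and let $0<d<s-1$. We claim that $\zeta=a-b$, with $a$ and $b$ holomorphic on $A_s$ and $B_s$, and with
\begin{equation}\label{linear}
|a|,\ |b|\leq Cd^{-n}\|\zeta\|_\infty/(1+|u|)\quad\text{on }A_{s-d},\ B_{s-d}.
\end{equation}

Cover $\{u\leq3\delta\}$ by balls of a small fixed radius, with bounded multiplicity. In the nerve of this covering take the graph distance to the $l$-th component of $B_3$, and smooth it by a partition of unity. We get functions $d_l$ with uniformly bounded gradient and Hessian. The nerve has bounded valence, so $\sum_le^{-m_1d_l}\leq C$ for a large fixed $m_1$. By Lemma \ref{bounded}, for a large fixed $m_2\geq2$ the bundle $T_W\otimes K_W^{-1}$ with the weight $e^{2m_1d_l-m_2\rho}$ has curvature at least $\omega$ in the sense of Nakano.

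Let $\vartheta$ be a function of $|w|$ equal to $1$ for $|w|\leq1/4$ and to $0$ for $|w|\geq3/8$. Let $\zeta_l$ be the part of $\zeta$ in the $l$-th cap. The manifold $\{u<s\delta\}$ is Stein. So the $L^2$ existence theorem \cite{Demailly} gives vector fields $\zeta'_l$ on it with
$$\bar\partial\zeta'_l=\zeta_l\,\bar\partial\vartheta,\qquad\int|\zeta'_l|^2e^{2m_1d_l-m_2\rho}\,\omega^n\leq C\|\zeta\|_\infty^2 .$$
Here we used that the caps have bounded volume, and that $\rho$ is bounded on them. Put $a=\sum_l(\vartheta\zeta_l-\zeta'_l)$ and $b=\sum_l((\vartheta-1)\zeta_l-\zeta'_l)$. By the mean value inequality on balls of radius $cd$, the $l$-th terms are at most $Cd^{-n}\|\zeta\|_\infty e^{-m_1d_l+m_2\rho/2}$. Summing gives \eqref{linear}, since $\rho$ is bounded above and $e^\rho\leq C/(1+|u|)$.

Now iterate. Put $\gamma_0=\gamma$, $s_0=3$ and $s_{k+1}=s_k-2^{-k-2}$. Suppose that $\gamma_k=\id+\zeta$ on $A_{s_k}\cap B_{s_k}$, with $\|\zeta\|_\infty\leq\epsilon_k$. Split $\zeta=a-b$, and use \eqref{linear} with $d=2^{-k-4}$. Let $\alpha_k,\beta_k$ be the time one maps of $a,b$. By Cauchy's estimates, $\gamma_{k+1}=\beta_k\circ\gamma_k\circ\alpha_k^{-1}$ is defined on $A_{s_{k+1}}\cap B_{s_{k+1}}$ and satisfies
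$$\epsilon_{k+1}\leq C\,2^{(2n+1)k}\epsilon_k^2,$$
as long as $2^{(n+1)k}\epsilon_k$ is small. For small $\epsilon$ this always holds, and $\sum2^{nk}\epsilon_k\leq C\epsilon$. Hence $\alpha_k\circ\dots\circ\alpha_0$ and $\beta_k\circ\dots\circ\beta_0$ converge on $A_{9/4}$ and $B_{9/4}$ to maps $\alpha,\beta$ with the stated bound and identity. They are $C^1$-close to the identity on $A_2$ and $B_2$, and so injective there.
\end{proof}

\section{Proof of Theorem \ref{embed}}

\begin{prop}\label{step}
For every stage $(W,\pi,u)$ there are a stage $(W',\pi',u')$ and an injective holomorphic map $g\colon W'\to W$ such that:

1) $\{u<-1\}$ is an open subset of $W'$, on which $\pi'=\pi$ and $u'=Lu$, and $g$ moves each of its points $p$ by at most $C/|u(p)|$;

2) up to homotopy, the inclusion $\{u<-1\}\subset M'$ is the inclusion of $M$ in a wedge of $M$ and finitely many models $T_J$, $J\in\sL$.
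\end{prop}

\begin{proof}
{\bf Step 1: the choice of the $\theta_i$.} We argue by descending induction on $i$. Let $\sK_i$ be the set of clusters $J^*$ of type $\sL$ which consist of $i$ vertical hyperplanes containing $\{z=0\}$ and of some non-vertical ones, whose largest height is $1$ and whose coefficients satisfy $|z_0|,|w_0|\leq C_2$. The constant $C_2$ depends only on $\sL$ and comes from Step 2.

The closure of $\sK_i$ in the space of coefficients is compact. In a limit configuration some members may have height zero. The others form a cluster $J$ with $|J|>i$. For nearby $J^*$ we use the same letter $J$ for the corresponding subset.

Apply Lemma \ref{expose} to $J$, with $K_1$ so large that the non-vertical members of any $J^*$ meet $\overline\BB$ only in $\{|w|<K_1\}$. Then choose $K$, and put $\Lambda=e^{-2C_0}KL$. We take $K$ so large that $e^{-2C_0}K\geq10K_1$, that $8\delta/\Lambda<\eta$, and that $\Lambda u_*$ has small flat charts on $\widehat T_J$ (Remark \ref{zoom}). Finally shrink the neighbourhood of the limit configuration so that
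\begin{equation}\label{defer}
\text{the members of }J^*\setminus J\text{ have height at most }\theta_{i+1}/\Lambda .
\end{equation}
For $i=n-1$ there are no such members.

Finitely many of these neighbourhoods cover $\sK_i$. So each $J^*\in\sK_i$ is assigned a subcluster $J$ and a map $E$, with constants from a finite set. Dilate all these data by a factor $h$, keeping the names $\sN,\sB,E,u_*$. Now $u_*=hq/|w+h|^2$, and the errors in Lemma \ref{expose} are $O(h^{1/4})$ for $|w|\leq1$. Choose $\theta_i$ so small that for $h\leq2\theta_i$ we have $Kh\leq\epsilon$ and
\begin{equation}\label{close}
|E-\id|\leq\epsilon\ \text{ on }\sN\cap\{|w|\leq1\},\qquad|E|\leq\epsilon\ \text{ on }\sB .
\end{equation}

\smallskip
{\bf Step 2: the choice of the caps.} We first note:

\smallskip
$(*)$ if a free component $F$ over $H$ meets the part $\{|z|,|w|\leq K_0/2\}$ of a flat chart, then $H$ is non-vertical, of height at most $2\max_F(-u)$.

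\smallskip
\noindent Indeed, we can move inside $H\cap\BB$ to a point where $-q$ is at least the smaller of $4\theta_{n-1}$ and the height (infinite if $H$ is vertical). This takes a Euclidean distance $O(\theta_{n-1}^{1/2})$, so the path lifts to $F$, and (S4) gives $(*)$. In particular such an $F$ has tiny diameter and lies in the chart.

Call a free component $F$ {\bf urgent} if $\max_F(-u)>\theta_{i(F)}/L$. There are finitely many. Let $F$ be urgent, over $H$. Take a flat chart centred at a maximum point of $-u$ on $F$, and let $I$ be its set of ramified hyperplanes. Let $J^*$ be the cluster of all members of $\sA$ within distance $R$ of $(0,1)\in\BB$. For large $R$ it contains $I$ and $H$.

Every other member of $J^*$ meets $H$ in $\BB$, hence near the origin. So $(*)$ applies to the members of $J^*\setminus I$. They meet all members of $I$, so the free components over them in the chart have $i(\cdot)=|I|$. Thus their largest height $h$ satisfies
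$$\theta_0/2L\leq h\leq2\theta_{|I|}.$$
They all lie in $\{|z|^2,|w|=O(h)\}$. The members of $I$ pass through this region, so they have a common point with $|z|^2=O(h)$. After a Heisenberg translation of this size they contain $\{z=0\}$. Then $J^*$ is the dilate by $h$ of a member of $\sK_{|I|}$, for a suitable $C_2$. This attaches to $F$ a cap and the data of Step 1.

Choose a maximal family of urgent components with disjoint caps. We claim that every urgent component $F'$ lies in the part $\{|w|<K_1h\}$ of a chosen cap. By maximality and \eqref{caps}, the corresponding chart contains a point of $F'$ with $-q\geq\theta_0/2L$. For large $R$ this point is within distance $R$ of $(0,1)$. So $F'$ lies over a member of $J^*\setminus I$, which proves the claim.

\smallskip
{\bf Step 3: the new stage.} Remove from $W$ the part $\{|w|\leq1/4\}$ of each chosen cap, and glue in the corresponding set $\sB\cup(\sN\cap\{|w|<3/4\})$. The gluing is the identity of $S_I$, so $\pi$ extends to a map $\pi'$.

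Let $\chi_1(|w|)$ be a fixed cut-off function, equal to $0$ for $|w|\leq1/2$ and to $1$ for $|w|\geq5/8$. Put $r=|w+h|$. Define $u'=Lu$ outside the caps, $u'=\Lambda u_*$ on the bodies, and on the necks
\begin{equation}\label{gauge}
u'=Lq\,\exp\Big(\chi_1\phi+\chi\big(\log\tfrac1r\big)+\chi\big(\log\tfrac{Kh}r\big)\Big).
\end{equation}
These definitions agree: \eqref{gauge} equals $Lu$ for $|w|\geq5/8$, and equals $\Lambda u_*$ for $r\leq e^{-2C_0}Kh$. On the necks,
\begin{equation}\label{size}
\tfrac12e^{-C_0}L/r\ \leq\ u'/q\ \leq\ 2L/r^2 .
\end{equation}
Let $W'=\{u'<4\delta\}$. For large $L$, \eqref{size} gives $q<|w|/8$ and $u<\delta$ on the necks of $W'$. On the bodies $u_*<\eta/2$. Hence the sublevel sets of $u'$ are compact. Condition (S1) is clear, and connectedness will follow from Step 5.

\smallskip
{\bf Step 4: the conditions (S2), (S3), (S4).} On $\BB$ the function $\log r$ is the real part of a holomorphic function with values in a horizontal strip. So it is pluriharmonic with bounded covariant derivatives, and $|\partial\log r|\leq1$ by the Schwarz lemma. Since $\chi''\leq1/8$ and $\kappa$ is small, \eqref{gauge} satisfies (S2) with a constant $C_1$ depending only on $n$ and $\chi$. This fixes $C_1$. The function $\Lambda u_*$ is given by the same formula for small $r$, and satisfies the same bounds on all of $\BB$. Outside the caps (S2) is inherited.

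For (S3), let $u'(p)\geq-1$. Away from the sets where $u'\neq Lu$, apply Remark \ref{zoom} to an old flat chart. If $p$ lies on a neck with $|w|\geq3K_1h$, first dilate by $1/r(p)$. By \eqref{gauge} and \eqref{size}, near $p$ we then have $u'=\Lambda'e^{\phi'}q$, with $\Lambda'\geq cL$ and $\|\phi'\|_{C^4}\leq C$. So Remark \ref{zoom} applies again. These two cases need only that $L$ be large, independently of the data of Step 1. At the remaining points we use the flat charts of $\Lambda u_*$.

For (S4), let $F'$ be a free component of $M'$ over $H$, and let $p\in F'$ have $-u'(p)>\theta_0$.

Suppose that $p$ lies in an inserted piece. By \eqref{size} and the lower bound for $h$, the point $\pi'(p)$ is at a distance from $(0,1)$ bounded in terms of the constants chosen before $R$. So $H\in J^*$ for large $R$. As $F'$ is free, $H\notin J$. Hence $F'$ lies in the body, and $-u'\leq\theta_{|I|+1}$ on it by \eqref{defer}. Moreover $F'$ maps onto $H\cap\BB$, which meets every member of $J$. So $i(F')\geq|J|\geq|I|+1$, as required.

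Suppose instead that $p$ lies outside the caps. Then it lies on an old free component $F$, which is not urgent by Step 2. By $(*)$, $F$ does not reach the removed sets. So $F'=F$, and $-u'(p)=-Lu(p)\leq\theta_{i(F')}$.

\smallskip
{\bf Step 5: the map $g$, and the topology.} The set $A_3\cap B_3$ is contained in the necks. By \eqref{close} we may apply Lemma \ref{split} with $\gamma=E$. The manifold $W'$ is the union of two open sets: the old part, which lies in $A_1$, and the union of the bodies with the parts $\{|w|<3/8\}$ of the necks. By \eqref{close}, $E$ maps the second set injectively into $B_2$. Put $g=\alpha$ on the first set and $g=\beta\circ E$ on the second. These agree on the intersection, and each is injective.

If $\alpha(p)=\beta(E(p'))$, then $E(p')$ is $C\epsilon$-close to $p$. By \eqref{close}, $p'$ then lies on a neck and is $C\epsilon$-close to $p$. So $p$ and $p'$ lie in the same one of the two sets, and $p=p'$. This proves 1).

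By (S3), $u$ has no critical point in $\{u\geq-1\}$. So $\{u<-1\}\subset M$ is a homotopy equivalence. In $S_I\cap\{q<0\}$ the three sets $\{|w|<3/8\}$, $\{|w|>1/4\}$ and $\{1/4<|w|<3/8\}$ are contractible, as one sees by shrinking $(v,t)$ to zero. Hence removing the sets $\{|w|\leq1/4\}$ does not change the homotopy type of $M$, and each inserted piece has the homotopy type of its $T_J$. They are glued along contractible sets. This proves 2).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{embed}]
Take coordinates $\zeta$ in which $\BB$ is the unit ball. Put $u_0=\Lambda_0(|\zeta|^2-1)$ and $W_0=\{u_0<4\delta\}$, with $\Lambda_0$ large. Conditions (S1)--(S3) hold. For large $R$, Lemma \ref{transverse} allows us to choose the origin so far from $\sA$ that (S4) holds too.

Proposition \ref{step} gives stages $(W_j,\pi_j,u_j)$ and injective holomorphic maps $g_j\colon W_{j+1}\to W_j$. Let $M_\infty$ be the increasing union of the sets $\{u_j<-1\}$. It is homotopy equivalent to a wedge of models, hence simply connected by Lemma \ref{morse}.

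Let $b\subset\BB$ be a small ball whose centre lies on all members of $\sA$ meeting it, and let $p\in M_\infty$ lie over $b$. Since $u_j(p)\to-\infty$, (S2) shows that for large $j$ the component of $\pi_j^{-1}(b)$ through $p$ is relatively compact in $\{u_j<-1\}$. By (S4) it is ramified along every member of $\sA$ meeting $b$. So $M_\infty\to\BB$ is an orbifold covering, and $M_\infty=M(\sA)$.

The maps $G_j=g_0\circ\dots\circ g_{j-1}$ are injective, with values in the bounded ball $W_0$. They are eventually defined on any compact subset of $M_\infty$. By Montel's theorem a subsequence converges to a bounded holomorphic map $G\colon M_\infty\to\CC^n$. On $\{|\zeta|<1/2\}$ the map $g_j$ moves points by at most $C/(\Lambda_0L^j)$. Thus $G$ is close to the identity near the origin, and its Jacobian is not identically zero. By Hurwitz's theorem $G$ is injective.
\end{proof}

\section{Proof of Theorem \ref{spheres}}

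Let $G$ be a symmetric matrix of size $n+1$ with entries in the ring of integers of $\QQ(\sqrt5)$. Assume that it has signature $(n,1)$ and that its conjugate over $\QQ$ is positive definite. View $G$ as the Gram matrix of a Hermitian form on the free module with basis $e_1,\dots,e_{n+1}$ over the integers of $\mathbb K=\QQ(\sqrt5,i)$. The unitary group of this module gives a cocompact arithmetic lattice of simple type in $PU(n,1)$.

Let $\Gamma_k$ be its principal congruence subgroup of level $k!$. For large $k$ it acts freely on $\BB$; put $Y_k=\Gamma_k\backslash\BB$. Suppose that $e_1,\dots,e_m$ span positive definite planes in pairs, and put $H_j=e_j^\perp$. Let $\sA_k$ be the union of the orbits $\Gamma_kH_j$, $j\leq m$. Members of the $j$-th orbit are said to have type $j$.

\begin{lemma}\label{congruence}
Given $R$, for all large $k$ the members of $\sA_k$ meeting a ball of radius $R$ have distinct types, and their polar vectors have as Gram matrix the corresponding principal submatrix of $G$.
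\end{lemma}

\begin{proof}
Let $e=\gamma e_i$ and $e'=\gamma'e_j$ be polar to two such members, with $\gamma,\gamma'$ congruent to the identity. The algebraic integer $\langle e,e'\rangle$ is congruent to $G_{ij}$ modulo $k!$. It is bounded in terms of $R$ at the given complex place, and by the Cauchy--Schwarz inequality at the other. So it equals $G_{ij}$ for large $k$. If $i=j$, then $e-e'$ is isotropic, hence zero because the conjugate form is definite.
\end{proof}

So for large $k$ the images $D_j\subset Y_k$ of the $H_j$ are smooth totally geodesic divisors with normal crossings. We use the following result of Stover and Toledo \cite[Theorem 1.2 and \S2]{ST}: {\em if $D$ is a smooth totally geodesic divisor in a smooth compact ball quotient by a congruence arithmetic lattice of simple type, then $\mathcal O(D)$ becomes a square on a finite \'etale covering.}

Pass to a covering on which this holds for all the $D_j$, and form the fibre product of the $m$ double coverings branched along their full preimages. Let $X_k$ be a connected component. It is a projective manifold, and an orbifold covering of $(Y_k,\frac12\sum D_j)$. Therefore
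$$\tilde X_k=M(\sA_k).$$

\begin{lemma}\label{sphere}
Let $m\geq3$. Suppose that the Gram matrix of $e_1,\dots,e_m$ has signature $(m-1,1)$ and non-positive off-diagonal entries, and that its proper principal submatrices are positive definite. Then for large $k$ the manifold $M(\sA_k)$ contains an embedded totally real $(m-1)$-sphere which is non-zero in homology.
\end{lemma}

\begin{proof}
Put $x_j=\langle\cdot,e_j\rangle$ and $J=\{H_1,\dots,H_m\}$. By the Perron--Frobenius theorem there are $c_j>0$ such that $\sum c_je_j$ is a negative vector. So $y_0=\sum c_jx_j$ has no zero on $\overline\BB$. Let $\Sigma$ be the simplex $\{x_j\geq0,\ y_0=1\}$ in the real span of the $e_j$. Its vertices lie in $\BB$, hence so does $\Sigma$. By Lemma \ref{congruence} it meets no other member of $\sA_k$.

The functions $a_j=\sqrt{x_j/y_0}$ are single valued on $M(\sA_k)$, and they give maps
$$M(\sA_k)\to T_J\to Q=\{\textstyle\sum c_ja_j^2=1\}\subset\CC^m .$$
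The preimage $S$ of $\Sigma$ in $T_J$ is totally real. It maps diffeomorphically onto the real ellipsoid in $Q$, which is a deformation retract of $Q$. The first map is an unramified covering over a neighbourhood of $S$, and $S$ is simply connected. So $S$ lifts to the required sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
Let $3\leq m\leq n$. Choose $c\in\QQ(\sqrt5)$ with $\frac1{m-1}<c<\frac1{m-2}$, whose conjugate has absolute value less than $\frac1{m-1}$. Let $G_0$ be the matrix of size $m$ with entries $1$ on the diagonal and $-c$ elsewhere. Its principal submatrix of size $l$ has eigenvalues $1+c$ and $1-(l-1)c$. Let $G$ be an integral multiple of $G_0\oplus\mathrm{Id}_{n+1-m}$ with integral entries.

Then $J=\{H_1,\dots,H_m\}$ is a cluster; let $\sL$ be the list of its subsets. By Lemma \ref{congruence} and Theorem \ref{embed}, for large $k$ the manifold $\tilde X_k$ is a bounded domain. By Lemma \ref{morse} it is homotopy equivalent to a wedge of $(m-1)$-spheres. By Lemma \ref{sphere} the wedge is not empty.
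\end{proof}

\section{Proof of Theorem \ref{galois}}

First let $n=2$. We apply the construction of section 5 with $m=3$ and
$$G=\begin{pmatrix}2&-\mu&0\\-\mu&2&-\mu\\0&-\mu&2\end{pmatrix},\qquad\mu=\frac{1+\sqrt5}2 .$$
Since $\det G=8-4\mu^2$, the matrix $G$ has signature $(2,1)$, while $\tau(G)$ is positive definite. By Lemma \ref{sphere}, for large $k$ the surface $\tilde X_k$ contains a totally real $2$-sphere. The normal bundle of this sphere is isomorphic to its tangent bundle, so its self-intersection is $\pm2$. The intersection form of an open subset of $\mathbb R^4$ vanishes. Hence {\em $\tilde X_k$ is not homeomorphic to an open subset of $\CC^2$.}

We shall show that the universal covering of $X_k^\tau$ is a contractible bounded domain for large $k$. Applied to $\tau^{-1}$ in place of $\tau$, this gives the theorem for $n=2$, with $X=X_k^{\tau^{-1}}$.

The surfaces $Y_k^\tau$ have ample canonical bundle and $c_1^2=3c_2$, so they are ball quotients \cite{Yau}. Let $y_k\in Y_k$ be the image of the point $H_1\cap H_2$. Choose compatible uniformizations $(\BB,x')\to(Y_k^\tau,y_k^\tau)$ for $k\geq k_0$. Their deck groups $\Gamma'_k$ form a descending sequence of normal subgroups of $\Gamma'_{k_0}$.

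\begin{lemma}\label{radius}
The injectivity radius of $Y_k^\tau$ tends to infinity.
\end{lemma}

\begin{proof}
It suffices to show that $\Delta=\bigcap\Gamma'_k$ is trivial. Put $\lambda=(3+4i)/5$. Let $g$ be the $\mathbb K$-rational unitary transformation equal to $\lambda$ on the span of $e_1,e_2$ and to $1$ on its orthogonal complement. For every $k$ there is $l\geq k$ with $g\Gamma_lg^{-1}\subset\Gamma_k$. So $g$ induces an \'etale map $(Y_l,y_l)\to(Y_k,y_k)$, whose differential at $y_l$ is $\lambda$ times that of the natural projection.

The conjugate map lifts to the automorphism $g'$ of $\BB$ which fixes $x'$ and has differential $\tau(\lambda)=\lambda^{\pm1}$ there. This $g'$ does not depend on $k$, and $g'\Gamma'_lg'^{-1}\subset\Gamma'_k$. So $g'\Delta g'^{-1}\subset\Delta$. As $\lambda$ is not a root of unity, a sequence of non-trivial positive powers of $g'$ tends to the identity. Since $\Delta$ is discrete, each $\gamma\in\Delta$ commutes with one of these powers. It then fixes the unique fixed point $x'$ of that power, and so $\gamma=1$.
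\end{proof}

The reflections $s_j(x)=x-\langle x,e_j\rangle e_j$ normalize $\Gamma_k$ and satisfy $(s_is_j)^{10}=1$. They induce involutions $\bar s_j$ of $Y_k$ which fix $D_j$ pointwise. Let $\sA'_k$ be the set of components of the preimages in $\BB$ of the curves $D_j^\tau$. Each component $H'$ of type $j$ is fixed pointwise by an involution $s'$ lifting $\bar s_j^\tau$. So $H'$ is a hyperplane, and $s'$ is the reflection in it.

Fix $R$ and let $k$ be large. Suppose that $H',H''\in\sA'_k$, of types $i$ and $j$, meet a common ball of radius $R$. Let $s',s''$ be their reflections.

If $i=j$, then $s's''$ belongs to $\Gamma'_k$ and moves the centre of the ball by at most $4R$. By Lemma \ref{radius} it is trivial, so $H'=H''$.

If $i\neq j$, the same argument gives $(s's'')^{10}=1$. Thus $s'$ and $s''$ generate a finite group, which has a fixed point $x\in H'\cap H''$. The image of $x$ in $Y_k^\tau$ is the conjugate of a point $y\in D_i\cap D_j$. For two reflections with polar vectors $e',e''$ of square norm $2$, the differential of their product at a common fixed point has trace $|\langle e',e''\rangle|^2-2$. By Lemma \ref{congruence}, the trace of $d(\bar s_i\bar s_j)$ at $y$ is therefore $G_{ij}^2-2$. This trace is an algebraic quantity, so conjugating it gives
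$$|\langle e',e''\rangle|=|\tau(G_{ij})|$$
for the polar vectors of $H'$ and $H''$.

Suppose now that members of all three types meet the ball. Since $G_{13}=0$, we can multiply their polar vectors by numbers of modulus one so that their Gram matrix is $\tau(G)$. This matrix is positive definite, which is impossible in signature $(2,1)$.

So each ball of radius $R$ meets at most two members of $\sA'_k$, and two such members intersect at one of two fixed angles. Hence $\sA'_k$ is $R$-sparse, for a fixed list of clusters with positive definite Gram matrices. The surface $X_k^\tau$ is an orbifold covering of $(Y_k^\tau,\frac12\sum D_j^\tau)$, so its universal covering is $M(\sA'_k)$. By Theorem \ref{embed} and Lemma \ref{morse}, this is a contractible bounded domain.

For $n>2$, multiply the surface $X$ by $n-2$ curves of genus two. Assertion 1) is clear. Assertion 2) follows from Lemma \ref{cancel}, because a neighbourhood of the sphere found above does not embed in $\CC^2$. \qed

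\section{Elementary lemmas}

\begin{lemma}\label{morse}
The model $T_J$ of a cluster is simply connected. It is contractible if the Gram matrix of $J$ is positive definite. It is homotopy equivalent to $S^{|J|-1}$ if the Gram matrix is indefinite and all its proper principal submatrices are positive definite.
\end{lemma}

\begin{proof}
Take unit ball coordinates $\zeta$ centred at a general point. As $|J|\leq n$, the affine equations of the hyperplanes have independent linear parts, so $\widehat T_J\cong\CC^n$. The critical points of the exhaustion $|\zeta|^2$ on $\widehat T_J$ lie over the points $\zeta_I$ of $\bigcap_{H\in I}H$ nearest to the origin, for $I\subset J$.

In homogeneous terms, $\zeta_I$ is the orthogonal projection of the centre to this intersection. So for a general centre it lies on no other member of $J$, and it differs from each $\zeta_{I\setminus\{H\}}$. Near each of the $2^{|J\setminus I|}$ points over $\zeta_I$ we then have
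$$|\zeta|^2=|\zeta_I|^2+\re\textstyle\sum_{i\in I}\mu_iv_i^2+|\zeta'|^2+O(|v|^4),\qquad\mu_i\neq0,$$
where $\zeta'$ is the coordinate along the intersection. So these critical points are non-degenerate, of index $|I|$.

If the Gram matrix of $I$ is positive definite, then $|\zeta_I|<1$. Otherwise $|\zeta_I|>1$ and $|I|\geq3$. Thus, up to homotopy, $\CC^n$ is obtained from $T_J$ by attaching cells of dimension at least $3$. In the second case of the statement there are no such cells. In the third there is exactly one, of dimension $|J|$.
\end{proof}

\begin{lemma}\label{transverse}
Let $\sA$ be $R$-sparse of type $\sL$, with $R\geq2$.

1) There is $r_0=r_0(\sL)>0$ such that each ball of radius $r_0$ lies in a ball $b$, of radius at most $1$, whose centre is on all members of $\sA$ meeting $b$. For every stage, each component of $\pi^{-1}(b)$ is obtained from $b$ by extracting square roots along some of these members.

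2) Given $R'$, if $R$ is large enough there is a point of $\BB$ at distance at least $R'$ from all members of $\sA$.
\end{lemma}

\begin{proof}
1) Consider the members within a small distance $s$ of a point, in unit ball coordinates centred there. Their normalized equations have constant terms $O(s)$. The Gram matrix of their linear parts is within $O(s^2)$ of one of finitely many invertible matrices, up to phases. So these members have a common point at distance $O(s)$. Take a ball of radius $O(s)$ about that point containing the original ball. If it meets a new member, repeat. This stops after at most $n$ steps. The last assertion follows from (S1) and the properness of $M\to\BB$, by contracting $b$ radially to its centre.

2) For any $n$ projective hyperplanes there is a point of $\BB$ at distance more than $R'$ from all of them: take it near a boundary point lying on none. The same point works for nearby $n$-tuples. By compactness it can be found in a fixed bounded subset of $\BB$. Apply this to the members meeting a ball of radius $R$.
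\end{proof}

\begin{lemma}\label{cancel}
Let $M$ be a connected complex surface on which a group $\Gamma$ of automorphisms acts cocompactly, and let $\mathbb D$ be the unit disk. If $M\times\mathbb D^k$ is biholomorphic to a bounded domain, then every relatively compact open subset of $M$ embeds holomorphically in $\CC^2$.
\end{lemma}

\begin{proof}
Let $F(y,\zeta)$ be a bounded embedding in $\CC^{k+2}$. The closure $\mathcal F$ of the set of maps $F(\gamma y,\zeta)$, $\gamma\in\Gamma$, is compact and $\Gamma$-invariant.

Let $c(F')$ be a polynomial in the Taylor coefficients of $F'\in\mathcal F$ at $\zeta=0$. It is a holomorphic function of $y$. Let $\mathcal F'\subset\mathcal F$ be closed, invariant and non-empty. By cocompactness $|c|$ attains its maximum on $\mathcal F'\times M$. By the maximum principle, $c(F')$ is then a constant of maximal modulus for some $F'\in\mathcal F'$.

Apply this first to a $k\times k$ minor of $\partial F/\partial\zeta$ which is not identically zero at $\zeta=0$, say that of the first $k$ components. The maps for which this minor equals the resulting non-zero constant form a closed invariant set. Take a minimal non-empty closed invariant subset of it. By the same remark and minimality, every Taylor coefficient is constant on this subset. So there are $\gamma_j\in\Gamma$ with $F(\gamma_jy,\zeta)\to f(\zeta)$, where $(f_1,\dots,f_k)$ is biholomorphic near $0$.

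For $y$ in a relatively compact open set and $j$ large, the equations $F_i(\gamma_jy,\zeta)=f_i(0)$, $i\leq k$, have a holomorphic solution $\zeta(y)$. Then $y\mapsto F(\gamma_jy,\zeta(y))$ is an embedding in an affine plane.
\end{proof}

\begin{thebibliography}{CaDS2}

\bibitem[BCG]{BCG} I. Bauer, F. Catanese, F. Grunewald, {\em Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. 199 (2015).

\bibitem[Be]{Bers} L. Bers, {\em Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[Bo]{Borel} A. Borel, {\em Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem[BS]{BS} D. Burns, S. Shnider, {\em Spherical hypersurfaces in complex manifolds}, Invent. Math. 33 (1976).

\bibitem[CaDS1]{CaDS1} F. Catanese, A. J. Di Scala, {\em A characterization of varieties whose universal cover is the polydisk or a tube domain}, Math. Ann. 356 (2013).

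\bibitem[CaDS2]{CaDS2} F. Catanese, A. J. Di Scala, {\em A characterization of varieties whose universal cover is a bounded symmetric domain without ball factors}, Adv. Math. 257 (2014).

\bibitem[CaFr1]{CaFr} F. Catanese, M. Franciosi, {\em On varieties whose universal cover is a product of curves}, Contemp. Math. 496 (2009).

\bibitem[CaFr2]{CaFr2} F. Catanese, M. Franciosi, {\em Mok tensors and orbifold quotients of bounded symmetric domains without ball factors}, arXiv:2602.01980.

\bibitem[De]{Demailly} J.-P. Demailly, {\em Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[DFW]{DFW} K. Diederich, J. E. Forn\ae ss, E. F. Wold, {\em Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type}, J. Geom. Anal. 24 (2014).

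\bibitem[Fo]{Forstneric} F. Forstneri\v c, {\em Noncritical holomorphic functions on Stein manifolds}, Acta Math. 191 (2003).

\bibitem[GR]{GR} G. Gonz\'alez-Diez, S. Reyes-Carocca, {\em Complex surfaces with mutually non-biholomorphic universal covers}, arXiv:2001.00436.

\bibitem[Gr]{Griffiths} P. Griffiths, {\em Complex-analytic properties of certain Zariski open sets on algebraic varieties}, Ann. of Math. 94 (1971).

\bibitem[Hi]{Hirzebruch} F. Hirzebruch, {\em Arrangements of lines and algebraic surfaces}, Arithmetic and Geometry II, Birkh\"auser, 1983.

\bibitem[Ka]{Kazhdan} D. Kazhdan, {\em Arithmetic varieties and their fields of quasi-definition}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2.

\bibitem[Ko]{Kodaira} K. Kodaira, {\em On K\"ahler varieties of restricted type}, Ann. of Math. 60 (1954).

\bibitem[KP]{KP} J. Koll\'ar, J. Pardon, {\em Algebraic varieties with semialgebraic universal cover}, J. Topol. 5 (2012).

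\bibitem[MS]{MS} G. D. Mostow, Y.-T. Siu, {\em A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. 112 (1980).

\bibitem[OAI]{OAI} OpenAI, {\em Symmetry of semialgebraic bounded domains with compact quotient}, preprint, September 2026, github.com/openai/math.

\bibitem[Se]{Serre} J.-P. Serre, {\em Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris 258 (1964).

\bibitem[Si]{Siegel} C. L. Siegel, {\em Analytic functions of several complex variables}, Institute for Advanced Study, Princeton, 1950.

\bibitem[ST]{ST} M. Stover, D. Toledo, {\em Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties}, Pure Appl. Math. Q. 18 (2022), 1771--1797; arXiv:2108.12404.

\bibitem[Ya]{Yau} S.-T. Yau, {\em Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977).

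\bibitem[Zh]{Zheng} F. Zheng, {\em Examples of non-positively curved K\"ahler manifolds}, Comm. Anal. Geom. 4 (1996).

\bibitem[Zi]{Zimmer} A. Zimmer, {\em Smoothly bounded domains covering compact manifolds}, arXiv:1910.05288.

\end{thebibliography}

\end{document}
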